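\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ob}{\bar{\mathcal{O}}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
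\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hyperbolic curves modulo $p^n$ and finite quotients of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. We prove that the stable model modulo $p^n$ of a hyperbolic curve over $K$ is determined by the outer Galois action on an explicit finite solvable quotient of its geometric fundamental group. The quotient has exponent $p^{O(n)}$, uniformly in the curve. This is a finite-level form of Mochizuki's anabelian theorem. We deduce an analogue for curves of Fontaine's conjecture on limits of semi-stable representations.
\end{abstract}

\tableofcontents

\section{Introduction}

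Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p>0$, and let $e=e(K)$ be its absolute ramification index. Write $\Ob$ for the ring of integers of an algebraic closure $\Kb$, and $\cG_K$ for $\Gal(\Kb/K)$. A \emph{hyperbolic curve of type} $(g,r)$ is the complement of an \'etale divisor of degree $r$ in a smooth proper geometrically connected curve of genus $g$, where $2g-2+r>0$. For such a curve $X$ over $K$, put $\Pi_X=\pi_1(X)$ and $\Delta_X=\pi_1(X_{\Kb})$. Stable models are always taken together with their marked divisor, which is not ordered.

For a profinite group $G$, let $D_dG$ be the closed subgroup generated by commutators and $d$-th powers, and let $D_d^i$ be the $i$-th iterate of $D_d$. Put $\ell=5$ if $p\neq5$, and $\ell=7$ if $p=5$. Let $X'$ be the smooth compactification of the cover of $X_{\Kb}$ with group $Q_X=\Delta_X/D_\ell^3\Delta_X$. The cover of $X'$ defined by $D_{p^N}^2\pi_1(X')$ is Galois over $X_{\Kb}$, and we denote its group by $\Gamma_N(X)$:
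\[
1\to \pi_1(X')/D^2_{p^N}\pi_1(X')\to\Gamma_N(X)\to Q_X\to1 .
\]
This is a finite solvable group of exponent dividing $\ell^3p^{2N}$, with an outer action of $\cG_K$. As an abstract group it depends only on $g,r,p,N$. We write $\Gamma_N(X)\sim\Gamma_N(Y)$ if there is an isomorphism $\Gamma_N(X)\to\Gamma_N(Y)$ compatible with the outer actions.

Grothendieck's anabelian conjecture concerns the Galois action on the whole of $\Delta_X$. We ask how much of $X$ is seen by the action on a finite quotient, and obtain the following answer.

\medskip
\noindent\textbf{Theorem A.} \emph{There is a constant $c$, depending only on $g$, $r$ and $p$, with the following property. Let $X$ and $Y$ be hyperbolic curves of type $(g,r)$ with stable models $\cX$ and $\cY$ over $\cO_K$, and let $n,N\geq1$.}
\begin{enumerate}
\item \emph{If $N\geq c(n+\log_pe)$ and $\Gamma_N(X)\sim\Gamma_N(Y)$, then $\cX$ and $\cY$ are isomorphic over $\cO_K/p^n$.}
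\item \emph{Conversely, there is an integer $c_X$, depending only on $X$ over $K$, such that $\Gamma_N(X)\sim\Gamma_N(Y)$ whenever $\cX$ and $\cY$ are isomorphic over $\cO_K/p^{c_XN}$.}
\end{enumerate}

In particular, once $e$ is bounded, a single finite quotient determines the special fibre of every stable curve of a given type. By (2), the linear growth of $N$ in (1) cannot be improved when $3g-3+r>0$. Theorem \ref{thm:congruence} also treats curves without stable reduction over $K$.

For the full fundamental group, Grothendieck's conjecture was proved by Tamagawa for affine curves over finitely generated fields (\cite{Tam}), and by Mochizuki for all hyperbolic curves over subfields of finitely generated extensions of $\bQ_p$ (\cite{Moc99}). Mochizuki later extended its isomorphism form to the case where $\bQ_p$ is replaced by $W(\bar{\bF}_p)[\frac1p]$ (\cite[Theorem 4.12]{Moc03}). There are also versions for quotients of bounded derived length (cf.\ \cite[Theorem 18.1]{Moc99}, \cite{Yam}, \cite{Met}). All these quotients are infinite. When $k$ is finite, one can combine Mochizuki's theorem with a compactness argument, but this gives no bound on the quotient and applies only to a compact set of curves. When $k$ is infinite, compactness is not available.

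In the linear setting, finite-level statements are well developed. Results of Raynaud (\cite{Ray}), Bondarko (\cite{Bon}), Liu (\cite{Liu}) and Vasiu--Zink (\cite{VZ}) recover a finite flat group scheme from its Galois module up to a bounded power of $p$. Moreover, Liu proved Fontaine's conjecture (\cite{Fon}), which implies that a limit of semi-stable representations with bounded weights is semi-stable. Linear information alone cannot give Theorem A. For example, when $k$ is algebraically closed, the canonical lifts of the Jacobians of ordinary curves of genus $2$ are Jacobians, and all of them have isomorphic Tate modules.

Theorem A yields a non-abelian analogue of Fontaine's conjecture. Let $\Delta$ be the profinite completion of the fundamental group of a surface of type $(g,r)$. Let $\Out^c(\Delta)$ be the profinite group of outer automorphisms which preserve the set of cuspidal inertia subgroups. We say that $\rho\colon\cG_K\to\Out^c(\Delta)$ \emph{comes from} $X$ if it is the outer action on $\Delta_X$, transported by an isomorphism $\Delta\cong\Delta_X$ which respects these subgroups.

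\medskip
\noindent\textbf{Theorem B.} \emph{Let $\rho\colon\cG_K\to\Out^c(\Delta)$ be a uniform limit of representations coming from curves $X_i$ with stable models $\cX_i$ over $\cO_K$. There is a stable marked curve $\cX$ over $\cO_K$, depending only on $\rho$, such that for every $n$ we have $\cX_i\cong\cX$ modulo $p^n$ for all large $i$. The representation $\rho$ comes from a curve if and only if the thicknesses of the nodes of the $\cX_i$ are bounded. In that case it comes from the generic fibre of $\cX$, and from no other curve.}
\medskip

For instance, the outer representations of curves with good reduction form a closed set, for every perfect residue field.

The outline of our argument is taken from Mochizuki (\cite{Moc99}, \cite{Moc03}). One transports a generic point of $X$ to a point of $Y$ by producing a line bundle of degree prime to $p$ on a twisted cover, and then compares the canonical embeddings using differential forms modulo $p^n$. The link between Galois sections and divisibility of the class of $\Pic^1$ is also known (cf.\ \cite{HS}). Our task is to carry out these steps with finite groups and with losses linear in $n$. We work over a valued field which contains $\Kb$, so that constants and Brauer classes disappear, and we replace the Hodge--Tate decomposition by torsors under connected finite flat group schemes (Section \ref{sec:torsion}). We split the Jacobian of an abelian cover into pieces which become semi-stable after little ramification. This gives the congruence for proper curves with very ample dualizing sheaf (cf.\ Theorem \ref{thm:canonical}). The tame cover $X'$ then reduces every hyperbolic curve to this case (Section \ref{sec:stable}).

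\section{Torsion Points and Kummer Classes}\label{sec:torsion}

For an abelian variety $A$ over $\Kb$, we write $\cA$ for its semi-abelian model over $\Ob$, and $\hat A[p^n]$ for the identity component of $\cA[p^n]$. The latter is finite flat over $\Ob$, and it is the $p^n$-torsion of a connected $p$-divisible group. We regard its $\Kb$-points as a subgroup of $A[p^n]$.

\subsection{Integral Homomorphisms}

\begin{defn}
A homomorphism $f\colon A[p^n]\to B[p^n]$ is \emph{integral} if it carries $\hat A[p^n](\Kb)$ into $\hat B[p^n](\Kb)$, and this restriction extends to a homomorphism $\hat A[p^n]\to\hat B[p^n]$ over $\Ob$.
\end{defn}

The extension is unique by flatness. The restriction of an integral homomorphism to $A[p^m]$, for $m\le n$, is again integral. We need Bondarko's theorem in the following slightly weakened form.

\begin{thm}[cf.\ \cite{Bon}, and {\cite[Section 1]{VZ}}]\label{thm:bondarko}
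Let $G$ and $G'$ be finite flat commutative group schemes of $p$-power order over $\cO_K$, and let $s\geq2+\log_pe$ be an integer. For every homomorphism $f\colon G_K\to G'_K$, the multiple $p^sf$ extends over $\cO_K$.
\end{thm}

\begin{lem}\label{lem:integral}
Let $A$ and $B$ be abelian varieties over $K$ with semi-stable reduction, let $s$ be as above, and let $n>2s$. If $f\colon A[p^n]\to B[p^n]$ is $\cG_K$-equivariant, then its restriction to $A[p^{n-2s}]$ is integral.
\end{lem}

\begin{proof}
We first check that $B[p^n]/\hat B[p^n](\Kb)$ is unramified. Use the Raynaud uniformization $B(\Kb)=E(\Kb)/\Lambda$, where $E$ is an extension of an abelian scheme by a torus and $\Lambda$ is fixed by inertia. Let $\tilde b\in E(\Kb)$ lift a point of $B[p^n]$, and let $\sigma$ be in the inertia group. Then $\sigma\tilde b-\tilde b$ lies in $E[p^n]$, and its image in the abelian scheme reduces to zero. Since the $p^n$-torsion of a torus is connected, $\sigma\tilde b-\tilde b$ lies in the identity component of $E[p^n]$, which is $\hat B[p^n]$.

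Thus $f$ induces a map from the generic fibre of the connected group $\hat A[p^n]$ to the generic fibre of an \'etale group scheme. By Theorem \ref{thm:bondarko}, this map is killed by $p^s$. Hence $f$ carries $\hat A[p^{n-s}](\Kb)$ into $\hat B[p^{n-s}](\Kb)$. Applying the theorem again, $p^sf$ extends to $\hat A[p^{n-s}]\to\hat B[p^{n-s}]$. This extension kills $\hat A[p^s]$ and takes values in $\hat B[p^{n-2s}]$. It therefore factors through $p^s\colon\hat A[p^{n-s}]\to\hat A[p^{n-2s}]$, and the resulting map extends $f$.
\end{proof}

\subsection{Kummer Classes over Gauss Fields}

\begin{defn}
A \emph{Gauss ring} is the strict henselization of the local ring of a smooth $\Ob$-curve at a generic point of its special fibre. Its fraction field is called a \emph{Gauss field}.
\end{defn}

A Gauss ring $R$ is a valuation ring with value group $\bQ$, and $\Omega_{R/\Ob}$ is free of rank one.

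\begin{lem}\label{lem:gauss}
Let $R$ be a Gauss ring with fraction field $L$.
\begin{enumerate}
\item The Brauer group of $L$ is trivial, and $\cG_L$ is a pro-$p$ group.
\item Every finite extension of $L$ is a Gauss field.
\item For every abelian variety $A$ over $\Kb$, we have $A(L)=A(\Kb)+\cA(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The field $L$ is algebraic over $\Kb(t)$, so Tsen's theorem applies. Since $R$ is strictly henselian with divisible value group, $\cG_L$ is its own wild inertia group.

(2) By the reduced fibre theorem (\cite{BLR95}), the normalization of a smooth $\Ob$-curve in a finite extension of its function field is of finite presentation and has reduced special fibre. It is therefore smooth at the generic points of that fibre. The assertion follows because normalization commutes with strict henselization.

(3) The ring $R$ is a union of discrete valuation rings $R_{K'}$, where $K'/K$ is finite and $R_{K'}$ is a filtered colimit of smooth $\cO_{K'}$-algebras. For $K'$ large, a given point of $A(L)$ thus extends to an $R_{K'}$-point of the N\'eron model of $A$ over $\cO_{K'}$. After translation by a point of $A(\Kb)$ which is unramified over $K'$, it lies in the identity component.
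\end{proof}

Let $\kappa_n\colon A(L)\to H^1(L,A[p^n])=\Hom(\cG_L,A[p^n])$ be the Kummer map. It kills $A(\Kb)$. Elements of its image are called \emph{Kummer classes}, and they form the kernel of the map to $H^1(L,A)$. For $P\in\cA(R)$ and an $\Ob$-linear derivation $\partial$ of $R$, we define $\partial P\in\Lie\cA\otimes R$ to be the linear form $\omega\mapsto\langle P^*\omega,\partial\rangle$ on invariant differentials.

\begin{prop}\label{prop:kummer}
Let $f\colon A[p^n]\to B[p^n]$ be integral.
\begin{enumerate}
\item Over every Gauss field, $f$ carries Kummer classes to Kummer classes.
\item There is a linear map $\theta_f\colon\Lie\cA/p^n\to\Lie\cB/p^n$ with the following property. If $R$ is a Gauss ring and the points $P\in\cA(R)$, $P_1\in\cB(R)$ satisfy $\kappa_n(P_1)=f\circ\kappa_n(P)$, then
\[
\partial P_1\equiv\theta_f(\partial P)\pmod{p^n}
\]
for every $\Ob$-linear derivation $\partial$ of $R$.
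\end{enumerate}
The formation of $\theta_f$ is compatible with composition and with transport of structure, including by isomorphisms which are semi-linear for an element of $\cG_K$.
\end{prop}

\begin{proof}
We say that an $\hat A[p^n]$-torsor $\cT$ is \emph{attached to} a section $P$ of $\cA$ if there is an equivariant map $j\colon\cT\to\cA$ such that $p^nj$ is the constant map $P$. Over a Gauss ring $R$, the class of such a torsor in $\Hom(\cG_L,A[p^n])$ is $\kappa_n(P)$. We record three facts over $R$.

First, every $P\in\cA(R)$ has an attached torsor. Indeed, $[p^n]^{-1}(P)$ is quasi-finite and flat over $R$, with non-empty special fibre. Since $R$ is henselian, its local scheme $\cT$ at a point of the special fibre is finite flat, and is open and closed. The residue field of $R$ is separably closed, so $\cT\times_R\cT$ is connected, and $\cT$ is a torsor under $\hat A[p^n]$.

Second, every torsor $\cT$ is attached to some point. The equivariant maps $\cT\to\cA$ form a torsor under the smooth group $\cA$, and this torsor has a section because $R$ is strictly henselian.

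Third, a torsor is determined by its class in $\Hom(\cG_L,A[p^n])$. This class determines the generic fibre, and an isomorphism of generic fibres extends since the scheme of isomorphisms is finite over the normal ring $R$.

Assertion (1) follows from the first two facts and Lemma \ref{lem:gauss} (3), by pushing out torsors along $f$.

For (2), let $S$ be an $\Ob/p^n$-algebra and $S[\epsilon]$ the ring of dual numbers. Let $N_A(S)$ be the group of isomorphism classes of $\hat A[p^n]$-torsors $\cT$ over $S[\epsilon]$ equipped with a section $t_0$ over $S$. By smoothness of $\cA$, there is an equivariant $j\colon\cT\to\cA$ with $j(t_0)=0$. Then $p^nj$ is an element of
\[
\ker\bigl(\cA(S[\epsilon])\to\cA(S)\bigr)=\Lie\cA\otimes S .
\]
It does not depend on $j$, because $p^n$ kills this group. We obtain a bijection $N_A(S)\cong\Lie\cA\otimes S$, whose inverse takes the fibre of $[p^n]$ on the formal group of $\cA$. The bijection is additive and natural in $S$, and multiplication by $a\in S$ corresponds to pulling back along $\epsilon\mapsto a\epsilon$. Push-out along $f$ is therefore given by a linear map $\theta_f$ over $\Ob/p^n$. The stated compatibilities are clear from this definition.

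Now let $\cT$ and $\cT_1$ be attached to $P$ and $P_1$. By the third fact, $\cT_1\cong f_*\cT$. Put $S=R/p^n$, and define $i_0,i_1\colon R\to S[\epsilon]$ by $i_0(a)=a$ and $i_1(a)=a+\epsilon\,\partial a$. The difference $i_1^*\cT-i_0^*\cT$ has a canonical section over $S$, and it is attached to $i_1^*P-i_0^*P=\partial P$. So it is the element of $N_A(S)$ corresponding to $\partial P$. The same holds for $\cT_1$ and $P_1$, and the congruence follows.
\end{proof}

\subsection{Semi-stable Reduction with a Group Action}

The Jacobian of an abelian cover of large degree may need a very ramified extension to become semi-stable. Its isotypic parts do not. Let $j(d)$ be a Jordan constant, so that every finite subgroup of $\GL_d$ in characteristic $0$ has an abelian subgroup of index at most $j(d)$.

\begin{lem}\label{lem:jordan}
Let $A$ be an abelian variety over $K$ with an action of a finite abelian group $H$ of order $h$. Suppose that every character of $H$ has multiplicity at most $d$ in $V_\ell A\otimes\bar\bQ_\ell$. Let $\ve\in\bQ[H]$ be a primitive idempotent, and put $A_\ve=(h\ve)A$. Then $A_\ve$ becomes semi-stable over a finite extension of $K$ of relative ramification index at most $j(d)(2d^2h^2)^d$.
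\end{lem}

\begin{proof}
The space $V_\ell A$ has a canonical filtration whose graded pieces come from a torus over $\bar k$, an abelian variety over $\bar k$ and a lattice. The group $H$ and a finite quotient of the inertia group $I_K$ act on these three objects by automorphisms (cf.\ \cite[Expos\'e IX]{SGA7}). Let $V$ be the sum of the graded pieces. Then $\tr(\sigma\gamma\,|\,V)\in\bZ$ for all $\sigma\in I_K$ and $\gamma\in H$. Let $\Phi$ be the image of $I_K$ in $\GL(\ve V)$. By Grothendieck's criterion, it suffices to bound $|\Phi|$.

The space $\ve V\otimes\bar\bQ_\ell$ is the sum of the eigenspaces $V_\chi$, where $\chi$ runs through one Galois orbit of characters of $H$. The formula
\[
\tr(\sigma\,|\,V_\chi)=h^{-1}\sum_{\gamma\in H}\chi(\gamma)^{-1}\tr(\sigma\gamma\,|\,V)
\]
shows that the characters of $\Phi$ on these spaces are Galois conjugate. So they have the same kernel, and $\Phi$ embeds in a single $\GL(V_\chi)$.

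An abelian subgroup of $\Phi$ embeds in a product of at most $d$ cyclic groups, each generated by an eigenvalue of an element of $\Phi$. Such an eigenvalue is a root of unity of degree at most $\dim V\le dh$ over $\bQ$, so its order is at most $2d^2h^2$. Jordan's theorem now gives the bound.
\end{proof}

\section{Metabelian Quotient and Canonical Embedding}\label{sec:metabelian}

Throughout this section, $X$ and $Y$ are \emph{proper} curves of genus $g\geq2$ over $K$. We assume that they have $K$-rational points, and stable models $\cX$ and $\cY$ over $\cO_K$. Put $P_N(X)=\Delta_X/D^2_{p^N}\Delta_X$, and let
\[
\phi\colon P_N(X)\longrightarrow P_N(Y)
\]
be an isomorphism compatible with the outer actions of $\cG_K$.

For $m\le N$, the group $\Delta_X/D_{p^m}\Delta_X$ is the $p^m$-torsion of the Jacobian $J_X$. So $\phi$ induces a $\cG_K$-equivariant isomorphism $\phi_m\colon J_X[p^m]\to J_Y[p^m]$, which is the restriction of $\phi_N$. Let $X_m\to X_{\Kb}$ be the cover with group $J_X[p^m]$. For a Gauss field $L$ and $x\in X(L)$, the class of the fibre of $X_m$ over $x$ is $\kappa_m([x-x_0])$, for any $x_0\in X(\Kb)$. We denote it by $\kappa_m(x)$, and use the same notation for other proper curves.

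\subsection{Transfer of Points}

\begin{prop}\label{prop:transfer}
There is a constant $c_1$, depending only on $g$ and $p$, such that the following holds whenever $m\geq1$ and $N\geq c_1(m+\log_pe)$.
\begin{enumerate}
\item The maps $\phi_m$ and $\phi_m^{-1}$ are integral.
\item For every Gauss field $L$ and every $x\in X(L)$, there is $y\in Y(L)$ with $\kappa_m(y)=\phi_m\circ\kappa_m(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) is Lemma \ref{lem:integral} applied to $\phi_N$ and its inverse. We prove (2) in three steps. Identify the groups of $X_m$ and $Y_m$ with one group $H$ by means of $\phi_m$. Put
\[
h=|H|=p^{2gm},\qquad M=4gm,\qquad\text{so that }p^M=h^2 .
\]
Let $A$ and $B$ be the Jacobians of $X_m$ and $Y_m$. The group $A[p^N]=D_{p^m}\Delta_X/D_{p^N}D_{p^m}\Delta_X$ is a characteristic subquotient of $P_N(X)$. So $\phi$ induces an $H$-equivariant isomorphism $\psi\colon A[p^N]\to B[p^N]$.

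\smallskip
\emph{Step 1. If $c_1$ is large enough, then $h\cdot\psi\circ\kappa_M(a)$ is a Kummer class for every Gauss field $L'$ and every $a\in A(L')$.}

The rational points of $X$ and $Y$ give actions of $\cG_K$ on $P_N(X)$ and $P_N(Y)$, and $K$-models of $X_m$ and $Y_m$. Conjugation by $\cG_K$ changes $\phi$ by inner automorphisms, and hence changes $\psi$ by elements of $H$. So $\psi$ has at most $h$ conjugates. We also have $|\Aut H|\le h^{2g}$. There is therefore an extension $K_1/K$ of degree at most $h^{2g+1}$ over which $\psi$ is equivariant and the action of $H$ is defined.

A character of $H$ has multiplicity $2g$ or $2g-2$ in the first cohomology of $X_m$, and likewise for $Y_m$. Let $\ve\in\bQ[H]$ be a primitive idempotent. By Lemma \ref{lem:jordan}, both $A_\ve$ and $B_\ve$ are semi-stable over a finite extension $K_\ve/K_1$ with
\[
\log_pe(K_\ve)\le\log_pe+c_0m ,
\]
where $c_0$ depends only on $g$ and $p$.

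Every point of $A_\ve[p^{N-2gm}]$ has the form $hb=(h\ve)b$ with $b\in A_\ve[p^N]$. Hence $\psi$ maps $A_\ve[p^{N-2gm}]$ into $B_\ve$. Choose $c_1$ so large that $N-2gm\geq M+2\lceil2+\log_pe+c_0m\rceil$. By Lemma \ref{lem:integral} over $K_\ve$, the restriction $\psi\colon A_\ve[p^M]\to B_\ve[p^M]$ is integral. Finally, $ha=\sum_\ve(h\ve)a$ with $(h\ve)a\in A_\ve(L')$, and Proposition \ref{prop:kummer} (1) applies to each term.

\smallskip
\emph{Step 2. We twist $Y_m$ by $x$, and show that $\Pic^1$ of the twist has an $L$-point.}

Let $\tilde X\to X_m$ and $\tilde Y\to Y_m$ be the maximal abelian \'etale covers of exponent $p^M$. By means of $\phi$, we identify $\Gal(\tilde X/X_{\Kb})$ with $E=\Gal(\tilde Y/Y_{\Kb})$, which is an extension of $H$ by $B[p^M]$.

Put $W=\Pic^1_{Y_m}$, and let $\tilde W\to W$ be its maximal abelian \'etale cover of exponent $p^M$. Then $\tilde Y=Y_m\times_W\tilde W$. Each element of $H$ acts on $W$ and lifts to $\tilde W$, and restriction to $\tilde Y$ identifies the group of all such lifts with $E$. After choosing base points, $\tilde W\to W$ becomes $[p^M]\colon B\to B$. The group $E$ acts on source and target by affine maps, whose linear part is the action of $H$ on $B$. Its subgroup $B[p^M]$ acts on $\tilde W$ by translations.

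Let $T$ be the fibre of $\tilde X$ over $x$, which is an $E$-torsor over $L$. For a projective $\Kb$-variety $U$ with an action of $E$, write $U^T=(T\times U)/E$ for its twist over $L$. Then $\tilde W^T$ and $W^T$ are torsors under the abelian variety $B^T$, and
\[
[W^T]=p^M[\tilde W^T]\quad\text{in }H^1(L,B^T).
\]

Choose a closed point $x'$ of $(X_m)_L$ over $x$. Its residue field $L'$ is a Gauss field, of degree dividing $h$ over $L$. Over $L'$, the torsor $T$ is induced from the fibre of $\tilde X\to X_m$ over $x'$. As a $B[p^M]$-torsor, this fibre has class $\psi\circ\kappa_M(x')$. Hence $B^T$ becomes $B$ over $L'$, and the restriction of $[\tilde W^T]$ is, up to sign, the image of $\psi\circ\kappa_M(x')$ in $H^1(L',B)$. By Step 1 this image is killed by $h$. Taking the corestriction, we find that $h^2=p^M$ kills $[\tilde W^T]$. So $[W^T]=0$.

\smallskip
\emph{Step 3. Conclusion.}

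The torsor $W^T$ is $\Pic^1$ of the curve $Y_m^T$, and it has an $L$-point by Step 2. As the Brauer group of $L$ vanishes, $Y_m^T$ has a divisor of degree one. As $\cG_L$ is pro-$p$, the degree of every closed point is a power of $p$. So $Y_m^T$ has an $L$-point. Such a point is an $E$-equivariant map $T\to Y_m$. It gives a point $y\in Y(L)$, together with an isomorphism of $H$-torsors between the fibre of $X_m$ over $x$ and the fibre of $Y_m$ over $y$.
\end{proof}

\subsection{Canonical Embedding}

The semi-abelian model $\cJ_X$ of $J_X$ is the relative $\Pic^0$ of $\cX$. By duality, $\Lie\cJ_X$ is the dual of $H^0(\cX,\omega_{\cX})$. If the dualizing sheaf $\omega_{\cX}$ is relatively very ample, then $\cX$ is a closed subscheme of the space $\bP(\Lie\cJ_X)$ of lines.

\begin{thm}\label{thm:canonical}
Suppose that $\omega_{\cX}$ and $\omega_{\cY}$ are relatively very ample, and that $N\geq c_1(m+\log_pe)$. Then $\theta=\theta_{\phi_m}$ induces an isomorphism
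\[
f\colon\cX_{\Ob/p^m}\longrightarrow\cY_{\Ob/p^m}.
\]
Let $\alpha$ and $\beta$ be automorphisms of $\cX_{\Ob}$ and $\cY_{\Ob}$, semi-linear for the same valuation-preserving automorphism of $\Kb$. If $\phi_m\alpha_*=\beta_*\phi_m$ on $J_X[p^m]$, then $f\alpha=\beta f$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:transfer} (1), $\theta$ is defined and invertible. Let $\eta$ be a generic point of the special fibre of $\cX_{\Ob}$. Let $R$ be the Gauss ring at $\eta$, with fraction field $L$, and let $x\in\cX(R)$ be the tautological point. Choose a generator $\partial$ of the module of $\Ob$-linear derivations of $R$, and let $y\in Y(L)$ be given by Proposition \ref{prop:transfer} (2).

By Lemma \ref{lem:gauss} (3), there are points $P\in\cJ_X(R)$ and $P_1\in\cJ_Y(R)$ which differ from the Abel--Jacobi images of $x$ and $y$ by constants. Up to a common sign, $\partial P$ and $\partial P_1$ are the linear forms
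\[
\omega\mapsto\langle x^*\omega,\partial\rangle\qquad\text{and}\qquad\omega\mapsto\langle y^*\omega,\partial\rangle .
\]
The point $x$ is pro-\'etale over the smooth locus of $\cX_{\Ob}$, and $\omega_{\cX}$ is globally generated. So $\partial P$ is a unimodular vector of homogeneous coordinates of $x$. The vector $\partial P_1$ lies on the line defined by the canonical image of $y$. By Proposition \ref{prop:kummer} (2),
\[
\partial P_1\equiv\theta(\partial P)\pmod{p^m}.
\]

Let $F$ be a form of degree $i$ in the homogeneous ideal of $\cY_{\Ob}$. Then $F(\partial P_1)=0$, and so $F(\theta(\partial P))=0$ in $R/p^m$. Since $R$ is faithfully flat over the local ring at $\eta$, the section $F\circ\theta$ of $\omega_{\cX}^{\otimes i}$ on $\cX_{\Ob/p^m}$ vanishes in a neighbourhood of $\eta$. This holds for every $\eta$. The section is defined over $\cO_{K'}/p^m$ for some finite extension $K'/K$, and $\cX_{\cO_{K'}/p^m}$ is Cohen--Macaulay. So the section is zero.

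Thus $\theta$ maps $\cX_{\Ob/p^m}$ into $\cY_{\Ob/p^m}$. The same argument for $\phi^{-1}$ gives the inverse map. The last assertion holds because $\theta$ is obtained from $\phi_m$ by a construction over $\Ob$ which is compatible with transport of structure.
\end{proof}

\section{Stable Model and Outer Galois Representation}\label{sec:stable}

We return to arbitrary hyperbolic curves of type $(g,r)$, and to the cover $X'$ with group $Q=Q_X$ defined in the introduction. Its genus $g'$ depends only on $g$, $r$ and $\ell$.

\subsection{The Tame Cover}

Let $(\cX,\cD)$ be the stable model of $X$ over $\Ob$, and let $\cX'$ be the normalization of $\cX$ in $X'$. Since $Q$ has order prime to $p$, the theory of admissible covers applies (cf.\ \cite[Section 3]{Moc95}, \cite{Sai}). It gives the following facts.

The curve $\cX'$ is semi-stable, $\cX'/Q=\cX$, and the nodes of $\cX'$ are the points above the nodes of $\cX$. The reduced preimage $\cD'$ of $\cD$ is a disjoint union of sections, and $Q$ acts freely away from $\cD'$ and the nodes. The special fibre has a topological description. Take a surface $\Sigma$ of type $(g,r)$ with disjoint vanishing cycles, which cut it into pieces of negative Euler characteristic according to the special fibre of $\cX$. Let $\Sigma_3\to\Sigma_2\to\Sigma_1\to\Sigma$ be the successive mod $\ell$ homology covers. Then the components and nodes of the special fibre of $\cX'$ correspond to the pieces and lifted cycles of $\Sigma_3$, with the same genera and stabilizers.

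We also use the following criterion (\cite[Theorem 3.6]{CFHR}), which holds in every characteristic. Let $Z$ be a connected proper nodal curve over an algebraically closed field, in which every proper subcurve meets its complement in at least three points. Then either $\omega_Z$ is very ample, or there is a finite map $Z\to\bP^1$ of degree two.

\begin{lem}\label{lem:tame}
The curve $\cX'$ is stable and $\omega_{\cX'}$ is relatively very ample. In the smooth locus of $\cX'$, the fixed scheme of a non-trivial element of $Q$ is a union of sections of $\cD'$, and every section of $\cD'$ occurs in such a fixed scheme.
\end{lem}

\begin{proof}
Let $\gamma$ be a vanishing cycle or a loop around a puncture. We claim that $\gamma$ is non-trivial in $\Gal(\Sigma_2/\Sigma)$. This is clear if $\gamma\neq0$ in $H_1(\Sigma,\bF_\ell)$. Otherwise $\gamma$ bounds a compact subsurface $S$ of positive genus, and it lifts to closed curves in $\Sigma_1$. Each component above $S$ has at least two boundary curves. If the other side of $\gamma$ contains a puncture, then a lift of $\gamma$ is either non-separating or has punctures on both sides. If it does not, then the components above that side also have at least two boundary curves. In this case the graph formed by the components and the lifts of $\gamma$ contains a cycle, and no lift is separating, since the deck group permutes the lifts transitively. In both cases the lifts are non-zero in $H_1(\Sigma_1,\bF_\ell)$, which proves the claim.

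The claim gives the assertion on fixed schemes, because the fixed scheme of a tame automorphism of a smooth relative curve is smooth over the base. It also shows that each piece of $\Sigma_2$ covers a piece of $\Sigma$ with index at least $5$ along every boundary curve and puncture. If the piece of $\Sigma$ has genus $g_0$ and $r_0$ boundary curves and punctures, then $2g_0-2+\frac45r_0>0$. By the Hurwitz formula, every piece of $\Sigma_2$ has genus at least two. The same is then true for $\Sigma_3$, so $\cX'$ is stable.

Let the elementary abelian group $G=H_1(\Sigma_2,\bF_\ell)$ act on the dual graph of $\Sigma_3$. The stabilizer $G_v$ of a vertex has rank at least two, since it contains the classes of two curves with intersection number one. The stabilizer $G_t$ of an edge is cyclic. Let $t$ join distinct vertices $v$ and $w$, and choose $a\in G_v\setminus G_t$ and $b\in G_w\setminus G_t$. If $a$ and $b$ are dependent modulo $G_t$, then $t$, $at$ and $a^2t$ all join $v$ to $w$. If they are independent, then $v$ and $w$ are joined by the three edge-disjoint paths
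\[
t,\qquad(at,\ abt,\ bt),\qquad(a^2t,\ a^2b^2t,\ b^2t).
\]
So every proper subcurve of the special fibre meets its complement in at least three points.

Finally, $G_v$ acts faithfully on the normalization of the corresponding component. If that curve were hyperelliptic, $G_v$ would embed in $\mathrm{PGL}_2(\bar k)$. This is impossible, as abelian subgroups of $\mathrm{PGL}_2(\bar k)$ of odd order prime to $p$ are cyclic. So the special fibre has no finite map of degree two to $\bP^1$, and its dualizing sheaf is very ample. The formation of $H^0(\omega)$ commutes with base change, and the lemma follows.
\end{proof}

\subsection{Congruence of Stable Models}

The group $\cG_K$ acts semi-linearly on the stable model over $\Ob$ of any hyperbolic curve over $K$. The following theorem contains Theorem A (1).

\begin{thm}\label{thm:congruence}
There is a constant $c$, depending only on $g$, $r$ and $p$, with the following property. Let $X$ and $Y$ be hyperbolic curves of type $(g,r)$ over $K$. Suppose that $n\geq1$, $N\geq c(n+\log_pe)$ and $\Gamma_N(X)\sim\Gamma_N(Y)$. Then their stable models over $\Ob$ are $\cG_K$-equivariantly isomorphic modulo $p^n$. If $X$ and $Y$ have stable reduction over $K$, then their stable models are isomorphic over $\cO_K/p^n$.
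\end{thm}

\begin{proof}
Let $\phi\colon\Gamma_N(X)\to\Gamma_N(Y)$ be compatible with the outer actions. The subgroup $P_N(X')$ is the unique Sylow $p$-subgroup of $\Gamma_N(X)$. So $\phi$ restricts to an isomorphism $P_N(X')\to P_N(Y')$, and induces an isomorphism $Q_X\to Q_Y$.

We pass to an extension $K'/K$ of degree bounded in terms of $g$, $r$ and $p$, in three stages. First, we arrange that $X$ and $Y$ have rational points, by taking hyperplane sections in the logarithmic tricanonical embeddings. These points give $K'$-models of $X'$ and $Y'$ with rational points, and actions of $\cG_{K'}$ on $\Gamma_N(X)$ and $\Gamma_N(Y)$. Next, $\cG_{K'}$ changes $\phi$ only by inner automorphisms. So the class of $\phi$ modulo conjugation by $P_N(Y')$ has at most $|Q_Y|$ conjugates, and we may assume that it is fixed. Then $\phi\colon P_N(X')\to P_N(Y')$ is compatible with the outer actions of $\cG_{K'}$. Last, we adjoin the $\ell$-torsion of the Jacobians of $X'$ and $Y'$, so that these curves have stable reduction (\cite{DM}).

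Put $m=n+2$. For a suitable $c$, Lemma \ref{lem:tame} allows us to apply Theorem \ref{thm:canonical} over $K'$ in genus $g'$. We obtain an isomorphism
\[
f'\colon\cX'_{\Ob/p^m}\longrightarrow\cY'_{\Ob/p^m}.
\]
The group $\Pi_X$ acts semi-linearly on $\cX'$, and the induced action on $J_{X'}[p^m]$ is the action by conjugation. The same holds for $Y$. By the last assertion of Theorem \ref{thm:canonical}, $f'$ is equivariant for $Q_X\cong Q_Y$.

Fixed schemes commute with base change, so $f'$ respects the sections above the marked divisors, by Lemma \ref{lem:tame}. Quotients by groups of order prime to $p$ also commute with base change. Hence $f'$ induces an isomorphism of marked curves $f\colon\cX_{\Ob/p^m}\to\cY_{\Ob/p^m}$.

Let $\sigma\in\cG_K$. By hypothesis, $\sigma$ has lifts to $\Pi_X$ and $\Pi_Y$ whose actions on $\Gamma_N(X)$ and $\Gamma_N(Y)$ correspond under $\phi$. Again by Theorem \ref{thm:canonical}, $f'$ intertwines the actions of these lifts. So $f$ commutes with $\sigma$, which proves the first assertion.

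Suppose now that both stable models are defined over $\cO_K$. Their scheme of isomorphisms is finite and unramified over $\cO_K$ (\cite{DM}, \cite{Knu}). Thus $f$ is an $\cO_K$-algebra map from its coordinate ring to $(\Ob/p^m)^{\cG_K}$. Normalize the valuation by $v(p)=1$. By Ax's theorem (\cite{Ax}), if $a\in\Ob$ satisfies $v(\sigma a-a)\geq m$ for all $\sigma\in\cG_K$, then some $b\in K$ satisfies
\[
v(a-b)\geq m-\frac{p}{(p-1)^2}\geq n .
\]
So modulo $p^n$, the map takes values in $\cO_K/p^n$.
\end{proof}

\subsection{The Converse}

Let $\cH$ be the Hilbert scheme over $\cO_K$ of stable marked curves of type $(g,r)$ embedded by $\omega(\cD)^{\otimes3}$. It is smooth (\cite{DM}, \cite{Knu}). Let $\cH^\circ\subset\cH_K$ be the open locus of smooth curves, and let $C$ be the completion of $\Kb$.

Let $X$ have stable model $\cX$ over $\cO_K$, and choose a corresponding point $u\in\cH(\cO_K)$. In \'etale coordinates centred at $u$, let $\bB_n$ be the closed polydisc of radius $|p|^n$. It lies in $\cH^\circ$ for large $n$. Any stable marked curve which is isomorphic to $\cX$ modulo $p^n$ is represented by a $K$-point of $\bB_n$, since a basis of $H^0(\omega(\cD)^{\otimes3})$ modulo $p^n$ lifts.

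We use two elementary facts about a torsor over $\cH^\circ$ under a finite group. It becomes trivial over $\bB_{n,C}$ for large $n$, by the implicit function theorem. If it is trivial over $\bB_{n,C}$, then its fibres at all $K$-points of $\bB_n$ are isomorphic over $K$, because each is identified with the $\cG_K$-set of connected components over $\bB_{n,C}$.

\begin{proof}[Proof of Theorem A (2)]
Put $\Gamma_N=\Gamma_N(X)$. The universal curve defines an $\Out(\Gamma_N)$-torsor over $\cH^\circ$, whose fibre at $Y$ is the set of outer isomorphisms $\Gamma_N\to\Gamma_N(Y)$. We must trivialize it over $\bB_{n,C}$ with $n=O(N)$. Choose $n_0$ so that the torsor for $N=1$ is trivial over $\bB_{n_0,C}$. The monodromy group over $\bB_{n_0,C}$ is then a subquotient of the group $G$ of automorphisms of $\Gamma_N$ which induce the identity on $\Gamma_1$.

Say that a finite group has \emph{length at most} $t$ if it has a subnormal series with $t$ elementary abelian $p$-groups as successive quotients. This property passes to subquotients. A $p$-subgroup of $\GL_d(\bZ/p^N)$ has length at most $N+\lceil\log_2d\rceil$. Indeed, modulo $p$ it is conjugate to a unitriangular group, where we can double the number of vanishing superdiagonals at each step, and after that we use the congruence subgroups.

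Put $P=P_N(X')$ and $U=D_{p^N}P$. Then $P/U$ and $U$ are free $\bZ/p^N$-modules, of ranks $2g'$ and at most $2g'p^{2g'N}$. The group $G$ acts trivially on the Frattini quotient of $P$, so its images in $\Aut(P/U)$ and $\Aut(U)$ are $p$-groups. They have length $O(N)$. The subgroup of $G$ acting trivially on $P/U$ and on $U$ is an extension of a subgroup of the cocycle group $Z^1(Q,P/U)$ by a subgroup of $Z^1(\Gamma_N/U,U)$. Both are abelian and killed by $p^N$. Hence $G$ has length at most $c_2N$, for an integer $c_2$ independent of $N$.

A $\bZ/p$-torsor on a closed polydisc over $C$ is given by the $p$-th root of a unit $1+F$, where $F(0)=0$ and $|F|<1$. On the concentric polydisc whose radius is $|p|^2$ times as large, we have $|F|<|p|^{p/(p-1)}$, and the torsor is trivial. The same therefore holds for torsors under any elementary abelian $p$-group. By induction on the length, our torsor is trivial over $\bB_{n,C}$ for $n=n_0+2c_2N$. We take $c_X=n_0+2c_2$.
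\end{proof}

\subsection{Limits of Outer Representations}

It remains to deduce the statement on limits.

\begin{proof}[Proof of Theorem B]
For each $N$, the quotient $\Gamma_N$ of $\Delta$ gives a continuous map $\Out^c(\Delta)\to\Out(\Gamma_N)$. Hence $\Gamma_N(X_i)\sim\Gamma_N(X_j)$ for all large $i$ and $j$. By Theorem \ref{thm:congruence}, for each $n$ the curves $\cX_i$ are isomorphic modulo $p^n$ for all large $i$. Choosing such isomorphisms along a subsequence, we obtain a formal stable marked curve over $\cO_K$. It is algebraizable because $\omega(\cD)$ is ample. Call the resulting curve $\cX$.

Two stable marked curves which are isomorphic modulo every $p^n$ are isomorphic. Indeed, their scheme of isomorphisms is finite and unramified, so its sets of points modulo $p^n$ are finite, and have non-empty inverse limit. Interleaving two sequences with the same limit $\rho$, we see that $\cX$ depends only on $\rho$.

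The thickness of a node with local equation $xy=a$ is $v(a)$, and the reduction of the curve modulo $p^n$ determines $\min(v(a),n)$. So the thicknesses of the nodes of the $\cX_i$ are bounded if and only if $\cX$ has smooth generic fibre.

Suppose that the generic fibre is smooth. Let $X$ be the corresponding hyperbolic curve, and let $\rho_X$ come from $X$. For each open normal subgroup $V$ of $\Out^c(\Delta)$, the universal curve defines an $\Out^c(\Delta)/V$-torsor over $\cH^\circ$. For large $i$, the curve $X_i$ is represented by a $K$-point of a polydisc $\bB_n$ over which this torsor is geometrically trivial. Hence $\rho$ and $\rho_X$ are conjugate modulo $V$. Since $\Out^c(\Delta)$ is compact, they are conjugate, and $\rho$ comes from $X$.

Conversely, suppose that $\rho$ comes from a curve $Y$, which we do not assume to have stable reduction over $K$. Let $\cY$ be its stable model over $\Ob$. For each $N$ we have $\Gamma_N(Y)\sim\Gamma_N(X_i)$ for large $i$. By Theorem \ref{thm:congruence}, $\cY$ and $\cX_{\Ob}$ are $\cG_K$-equivariantly isomorphic modulo every $p^n$. As above, an inverse limit of finite sets gives a $\cG_K$-invariant $\cO_C$-point of their scheme of isomorphisms. This is an $\Ob$-point, since that scheme is finite over $\Ob$. On generic fibres it descends to $K$. So the generic fibre of $\cX$ is smooth, and the corresponding hyperbolic curve is isomorphic to $Y$.
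\end{proof}

\end{document}
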